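# Heights for vector bundles on abelian varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** An algebraic point $P$ of an abelian variety defines a movable curve class. We show that the successive minima of the fibre at $P$ of a vector bundle are its Harder–Narasimhan slopes for this class, up to $\varepsilon\hat h(P)$. The exceptional points lie in a proper closed subset or obey a gap principle. There is no restriction on the degree of $P$. As an application, we compare Jahnel's height of a line bundle with the heights of its divisors.

## 1 Introduction

In this paper we extend the theorem of Néron and Tate from line bundles to vector bundles. The fibre of a line bundle at an algebraic point has one invariant, the height. The fibre of a vector bundle is a lattice, and we want to know all its successive minima. The question comes from Jahnel's paper [Ja], where the height of a line bundle is defined by normalizing the determinant of its lattice of sections. Whether this number is the height of a divisor depends on the minima of that lattice, which is a fibre of a Picard bundle.

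Varieties are irreducible and, like their points, defined over $\overline{\mathbb Q}$. Heights are absolute and logarithmic. Line bundles are written additively.

Let $A\ne0$ be an abelian variety. For a line bundle $N$ on $A$, let $\hat h_N$ be the quadratic part of its canonical height. Fix a symmetric very ample $L$ and put $\hat h(P)=\hat h_L(P)=\|P\|^2$. Every point $P$ defines a real curve class
$$\alpha_P:\ N\longmapsto \hat h_N(P).$$
Effective divisors on $A$ are nef, so $\alpha_P$ is movable. Harder–Narasimhan filtrations exist for all movable classes [GKP, §2].

**1.1. Definition.** Let $E$ be a torsion-free coherent sheaf of rank $r$ on $A$. For a movable class $\alpha$, let
$$\mu_1(E,\alpha)\le\dots\le\mu_r(E,\alpha)$$
be its Harder–Narasimhan slopes, counted with multiplicity. Fix a Weil height $h$ for $\mathcal O(1)$ on the scheme $\mathbf P(E)$ of rank one quotients. If $E$ is locally free at $P$, the *minimum* $\lambda_i(E,P)$ is the infimum of all $\lambda$ such that $\mathbf P(E_P)$ contains $i$ linearly independent points of height at most $\lambda$.

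**1.2. Definition.** For an integer $c\ge2$, a *$c$-chain* consists of points $P_1,\dots,P_c\in A$ with
$$\hat h(P_1)\ge c,\qquad \hat h(P_{j+1})\ge c\,\hat h(P_j),\qquad \Big\|\frac{P_j}{\|P_j\|}-\frac{P_l}{\|P_l\|}\Big\|\le\frac1c$$
for all $j,l$. A set is *sparse* if, for some $c$, it contains no $c$-chain. It is *negligible* if it lies in the union of a sparse set and a proper closed subset.

Sets of bounded height are sparse. Any $c$ members of a $2c$-chain form a $c$-chain, so finite unions of negligible sets are negligible. Our main result is the following.

**1.3. Theorem.** *Let $E$ be a torsion-free sheaf of rank $r$ on $A$ and let $\varepsilon>0$. Then all $P\in A(\overline{\mathbb Q})$ outside a negligible set satisfy*
$$|\lambda_i(E,P)-\mu_i(E,\alpha_P)|\le\varepsilon\,\hat h(P)\qquad(i=1,\dots,r).\tag{1}$$

This is an arithmetic counterpart of the restriction theorem of Mehta and Ramanathan, with a point in place of a general curve of large degree.

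**1.4. Corollary.** *There are a proper closed subset $Z\subset A$ and a constant $c$, depending only on $(A,L,E,h,\varepsilon)$, with the following property. For every subgroup $\Gamma\subset A(\overline{\mathbb Q})$ of finite rank $\rho$, the heights of the points of $\Gamma\setminus Z$ violating (1) lie in the union of $[0,c]$ and at most $c^{\rho+1}$ intervals $[u,cu]$. In particular, they are bounded.*

There is a version for arbitrary varieties over $A$.

**1.5. Theorem.** *Let $\pi:X\to A$ be a surjective morphism from a projective variety, $D$ a line bundle on $X$, and $E\subset\pi_*D$ a subsheaf of rank $r\ge1$. For $\varepsilon>0$,*
$$h_D(x)\ge\tfrac1r\,\hat h_{\det E}(\pi x)-\varepsilon\,\hat h(\pi x)$$
*holds for all $x\in X(\overline{\mathbb Q})$ outside a proper closed subset and the preimage of a sparse set.*

**1.6. Corollary.** *Let $X$ be smooth. The following inequalities hold with exceptions of the same kind.*

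a) *If $\pi$ is generically finite, then $\big|h_D(x)-\hat h_{\mathrm{Nm}\,D}(\pi x)/\deg\pi\big|\le\varepsilon\hat h(\pi x)$.*

b) *Suppose that, outside a closed subset of $A$ of codimension at least two, $\pi$ is an étale locally trivial bundle of flag varieties (or points). Then $h_{K_X}(x)\le\varepsilon\hat h(\pi x)$. This applies to the symmetric powers $C^{(d)}$, $d\ge g$, of any curve of genus $g\ge1$.*

**1.7.** We return to line bundles. Let $V$ be smooth and projective of dimension $n$. Let $\mathcal T$ be an ample metrized line bundle on $V$, which defines a height $h_{\mathcal T}$ for divisors and the degree $\deg V$. Let $A$ be a component of $\operatorname{Pic}V$, with an origin chosen, whose members $\Lambda$ have $h^0=r>0$ and no higher cohomology. Jahnel's normalization [Ja, 1.3] leads to the number
$$\hat c_1(\Lambda)\,\hat c_1(\mathcal T)^n-\frac{\deg V}{r}\,\widehat{\deg}\det R\Gamma(V,\Lambda),$$
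which does not change when the metric of $\Lambda$ is rescaled.

Take models and metrics from a fixed Poincaré bundle $\mathcal Q$ on $V\times A$. Put $E=(\mathrm{pr}_{A*}\mathcal Q)^\vee$, and let $N=\langle\mathcal Q,\mathcal T,\dots,\mathcal T\rangle$ be the Deligne pairing. Then the number above is a Weil height for $N+\frac{\deg V}{r}\det E$. We denote such a height by $h_{\rm J}$.

**Theorem.** a) *For $\Lambda$ outside a negligible set, the $i$-th minimum of $h_{\mathcal T}$ on the linear system $|\Lambda|$ differs by at most $\varepsilon\hat h(\Lambda)$ from*
$$h_{\rm J}(\Lambda)+\deg V\cdot\big(\mu_i(E,\alpha_\Lambda)-\tfrac1r\alpha_\Lambda(\det E)\big).$$

b) *Let $V$ be a curve of genus $g\ge2$ whose Jacobian has Picard number one. Let $\mathcal T=\mathcal O(x)$ and $A=\operatorname{Pic}^dV$ with $d\ge2g-1$. If $\Lambda$ runs through a group of finite rank and $\hat h(\Lambda)\to\infty$, then*
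$$\inf_{D\in|\Lambda|}h_{\mathcal T}(D)\ \sim\ h_{\rm J}(\Lambda)\ \sim\ \frac{\hat h_\Theta(\Lambda)}{d-g+1},$$
*and all the other minima have the same asymptotics.*

In degree $g$, Jahnel compares $h_\Theta$ with the height of a divisor up to a correction term $h_R$ [Ja, 2.8]. By 1.6.a), that term is of smaller order, for every curve and with the exceptions stated there.

**1.8. Remark.** For line bundles, (1) is the theorem of Néron and Tate. For the ideal sheaf of a subscheme of codimension at least two, it is the bound for generalized greatest common divisors which Silverman [Si] derived from Vojta's conjecture, by analogy with [BCZ]. McKinnon [McK] proved a special case. Levin [Le] recently proved the bound for rational points of abelian surfaces, and Gao [Ga] proved the function field analogue.

As reported in [Le], two proofs of Vojta's conjecture for points of bounded degree were announced in December 2026, one by Alpöge and a collaborator and one by OpenAI. We do not use them. They would give 1.6.b) for points over a fixed number field, so we do not claim that case as new. They may also give another approach to (1) over a fixed number field. Our theorems determine all the minima, allow points of unbounded degree, and have no discriminant term. We know of no earlier result of this kind in higher rank.

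In this generality the sparse set is necessary. Let $E$ be the ideal sheaf of the origin of an abelian surface. Then $\mu_1=0$, while $\lambda_1(E,P)/\hat h(P)\to-1/L^2$ along every smooth curve in $|L|$ through the origin. The bound for the heights in 1.4 is ineffective.

**1.9. Remark.** We follow the method of Vojta [Vo] and Faltings [Fa]. Levin [Le] also uses their line bundles for this kind of problem, and passes to the product theorem by taking a norm. The additional step here is the construction of sections by holomorphic Morse inequalities and the law of large numbers. A probabilistic evaluation of Morse integrals occurs in Demailly's work on jet differentials [De2]. The horizontal curvature used in Section 3 is related to slopes in Finski's work [Fi]. The minimal family of Section 2 replaces Faltings' induction on subvarieties.

## 2 A minimal family through the exceptional points

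Let $\mathcal K$ be the compact set of movable classes with $\alpha(L)=1$. For non-torsion $P$, put $\bar\alpha_P=\alpha_P/\hat h(P)\in\mathcal K$. Everything will be deduced from a lower bound for the first minimum.

**2.1. Proposition.** *Given $E$, $\alpha\in\mathcal K$ and $\varepsilon>0$, there is a neighbourhood $\mathcal V$ of $\alpha$ such that the set*
$$\Sigma_{\mathcal V}=\{P:\ \bar\alpha_P\in\mathcal V,\ \ \lambda_1(E,P)<(\mu_1(E,\alpha)-\varepsilon)\hat h(P)\}$$
*is negligible.*

**2.2.** Until the end of Section 5 we assume that this is false. Then there is an ultrafilter on $A(\overline{\mathbb Q})$ containing all the $\Sigma_{\mathcal V}$ and no negligible set. The words *almost all*, limits, and the symbols $o(\hat h)$ and $O(\hat h)$ refer to it. Thus $\hat h(P)\to\infty$ and $\bar\alpha_P\to\alpha$, and every member of the ultrafilter contains $c$-chains for all $c$.

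For almost all $P$ choose $x_P\in\mathbf P(E_P)$ with
$$h(x_P)<(\mu_1(E,\alpha)-\varepsilon)\hat h(P).\tag{2}$$
Since $\mathcal O(1)+kL$ is very ample on $\mathbf P(E)$ for large $k$, every Weil height of $x_P$ is $O(\hat h)$.

The *closure* of a family $(z_P)$ of points of a projective scheme is the smallest closed subset containing almost all $z_P$. It is irreducible. Call the family *slow* if its ample heights are $o(\hat h)$.

For a slow family $(t_P)$ in a projective space, let $W$ be the closure of $(x_P,t_P)$. Choose $(t_P)$ so that
$$e=\dim W-\dim\mathrm{pr}_2(W)$$
is minimal. Let $\mathcal Y\to W$ be a projective resolution, and let $q:\mathcal Y\to T$ be the Stein factorization of $\mathcal Y\to\mathrm{pr}_2(W)$. Let $\pi:\mathcal Y\to A$ be the natural map. It is surjective because proper closed subsets are negligible.

Almost all $(x_P,t_P)$ lift to points $y_P\in\mathcal Y$, whose closure is $\mathcal Y$. We write $h$ also for nonnegative ample heights on $\mathcal Y$ and $T$. A big height dominates every height outside a proper closed subset. Hence $h(y_P)=O(\hat h)$, the family $q(y_P)$ is slow, and $e\ge1$, since the family $(P)$ is not slow.

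Let $T^0\subset T$ be a smooth affine open subset over which $q$ is smooth. The fibres $Y_t$, $t\in T^0$, are irreducible of dimension $e$. The general one maps generically finitely to $\mathbf P(E)$.

**2.3. Lemma.** a) *A morphism $\phi:\mathcal Y\to\mathbf P^N$ with $\phi(y_P)$ slow is constant on the general fibre of $q$.*

b) *Let $w:\mathcal Y\dashrightarrow\mathbf P^e$ be dominant on the general fibre of $q$, and let $C\ge1$. There is $\kappa>0$ such that, for almost all $P$, no nonzero form of degree at most $C$ and height at most $\kappa\hat h(P)$ vanishes at $w(y_P)$.*

**Proof.** Let $(t'_P)$ be a slow family in $\mathbf P^N$, and let $W'$ be the closure of $(y_P,t'_P)$. The family $(t_P,t'_P)$ is slow too. By minimality, the nonempty fibres of $W'\to T\times\mathbf P^N$ have dimension at least $e$. So the general one is a whole general fibre $Y_t$.

For a), take $t'_P=\phi(y_P)$. If b) fails, choose for almost all $P$ a form of degree at most $C$ vanishing at $w(y_P)$, with height within $1$ of the infimum. Almost all these forms have the same degree, and their coefficient vectors $t'_P$ are slow. Then a nonzero form vanishes on $w(Y_t)$, which is impossible. □

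## 3 An observation concerning Morse integrals

Let $\psi:A\to A'$ be a quotient, $\phi=\psi\pi$, and $L'$ a symmetric very ample line bundle on $A'$. Let $D$ be a line bundle on $\mathcal Y$, and let $m\ge2$ and $M\ge1$ be integers. For positive integers $a=(a_1,\dots,a_m)$, put $d_i=a_i^2$ and
$$\mathcal L_a=\sum_i d_iD_i+M\sum_{i<j}(a_i\phi_i-a_j\phi_j)^*L'$$
on $\mathcal Y^m$. Subscripts denote pullback from the factors. Put $n=em$.

**3.1. Definition.** $D$ is *admissible* if $\psi,L',m,M$ and $\vartheta>0$ can be chosen so that
$$\operatorname{vol}\big(\mathcal L_a|_{Y_{t_1}\times\dots\times Y_{t_m}}\big)\ge\vartheta\prod_i d_i^{\,e}$$
for all $a$ and all $t_1,\dots,t_m\in T^0$.

For a real $(1,1)$-form $\Omega$ on a compact complex $n$-fold, let $I(\Omega)$ be the integral of $\Omega^n$ over the set where $\Omega$ has at most one negative eigenvalue. Demailly's Morse inequality [De1] says that a line bundle with curvature form $\Omega$ has volume at least $I(\Omega)$.

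Fix a point $t\in T(\mathbb C)$ generic over $\overline{\mathbb Q}$, and put $Y=Y_t$. Let $\omega$ and $\omega'$ be the translation invariant forms representing $L$ and $L'$.

**3.2. Lemma.** *Let $\theta$ be a smooth curvature form of $D$. On $Y^m$ put*
$$\Theta=\sum_i\theta_i,\qquad\eta=\sum_{i<j}(\phi_i-\phi_j)^*\omega',$$
*and let $\rho$ be the generic rank of $\eta$. Let $J$ be the integral of $\Theta^{n-\rho}\wedge\eta^\rho$ over the set where $\Theta|_{\ker\eta}$ has at most one negative eigenvalue. If $J>0$, then $D$ is admissible.*

**Proof.** The form $(\Theta+M\eta)^n$ is a polynomial in $M$ of degree at most $\rho$. So $M^{-\rho}(\Theta+M\eta)^n$ converges boundedly to $\binom n\rho\Theta^{n-\rho}\wedge\eta^\rho$. Where this limit is nonzero, $\eta$ has rank $\rho$ and $\Theta|_{\ker\eta}$ is nondegenerate. At such a point, $\Theta+M\eta$ has as many negative eigenvalues as $\Theta|_{\ker\eta}$ once $M$ is large. Therefore
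$$M^{-\rho}I(\Theta+M\eta)\to\tbinom n\rho J.$$
Fix $M$ with $I(\Theta+M\eta)>0$.

Let $\Omega_a$ be the curvature form of $\mathcal L_a$ built from $\theta$ and $\omega'$. For $a=(1,\dots,1)$ it is $\Omega_1=\Theta+M\eta$. The integrand of $I$ depends continuously on the form, since the determinant vanishes wherever the signature changes. So $I(\Omega_1)$, taken over $\prod Y_{t_i}$, is continuous in $(t_i)\in T^0(\mathbb C)^m$. It therefore has a positive value $\vartheta$ at some tuple which is generic over $\overline{\mathbb Q}$.

Now $\omega'$ is translation invariant. Hence, at every point, the associated hermitian forms satisfy
$$\Omega_a(v_1,\dots,v_m)=\Omega_1(a_1v_1,\dots,a_mv_m).$$
They have the same signature, and $I(\Omega_a)=\vartheta\prod d_i^{\,e}$ at the chosen tuple. This gives the volume bound at the generic point of $T^m$. Upper semicontinuity of $h^0$ gives it everywhere on $(T^0)^m$. □

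Let $B$ be the identity component of the stabilizer of $\pi(Y)$. Like every abelian subvariety of $A_{\mathbb C}$, it is defined over $\overline{\mathbb Q}$.

**3.3. Lemma.** *Let $A'=A/B$ and let $H$ be ample on $\mathcal Y$. Then $H-k\phi^*L'$ is admissible for every $k\ge1$.*

**Proof.** The variety $\phi(Y)$ has finite stabilizer, so no nonzero invariant vector field is tangent to it. Hence, for large $m$ and general $(y_1,\dots,y_m)\in Y^m$, the subspaces $d\phi(T_{y_i}Y)$ of $\operatorname{Lie}A'$ have intersection zero. At such points $\ker\eta=\bigoplus_i\ker d\phi_i$.

Take for $\theta$ a Kähler form in the class of $H$ minus $k\phi^*\omega'$. Then $\Theta$ is positive on $\ker\eta$ almost everywhere, and $J>0$. □

**3.4.** Suppose that $S=\pi(Y)$ is a coset of $B$, of dimension $b\ge1$, and put $f=e-b$. Let $D_0$ be the pullback of $\mathcal O(1)$ to $\mathcal Y$. Let $\delta>0$ be its degree on the general fibre of $Y\to S$. Define the *average class*
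$$N_B=\frac{\pi_*(D_0^{f+1}\cdot Y)}{(f+1)\delta}\ \in\ \mathrm{NS}(S)_{\mathbb Q}=\mathrm{NS}(B)_{\mathbb Q}.$$

**Proposition.** *If $N\in\operatorname{Pic}(A)_{\mathbb Q}$ and $N_B-N|_B$ is ample, then a positive multiple of $D_0-\pi^*N$ is admissible.*

**Proof.** We verify the condition of 3.2 with $\psi=\mathrm{id}$ and $L'=L$. Represent $D_0-\pi^*N$ by a form $\theta$ which is the pullback of a Fubini–Study form from $\mathbf P(E)$ plus the pullback of an invariant form from $A$. For some $c>0$, the form $\theta+c\pi^*\omega$ is positive on a dense Zariski open subset $Y^\circ\subset Y$, on which $Y\to S$ is also a submersion.

For $y\in Y^\circ$, the form $\theta$ is positive on $\ker d\pi$. The $\theta$-orthogonal complement of $\ker d\pi$ is identified with $\operatorname{Lie}B$ by $d\pi$. The restriction of $\theta$ to this complement is a hermitian form $G(y)\ge-c\omega$ on $\operatorname{Lie}B$. We regard $G$ as a random variable for the probability measure $\mathbf p$ proportional to $\theta^f\wedge\pi^*\omega^b$.

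For a real number $c'$ and an invariant form $\chi$ of type $(b-j,b-j)$, we have pointwise
$$(\theta+c'\pi^*\omega)^{f+j}\wedge\pi^*\chi=\binom{f+j}{j}\,\theta^f\wedge\pi^*\big((G+c'\omega)^j\wedge\chi\big).\tag{3}$$
The left side is smooth on the compact manifold $Y$. Thus all coefficients of all exterior powers of $G+c'\omega$ are $\mathbf p$-integrable. Integrating (3) with $j=1$ and $c'=0$ shows that the mean $\mathbb E\,G$ is the invariant form representing $N_B-N|_B$. So $\mathbb E\,G$ is positive definite.

On $(Y^\circ)^m$, the kernel of $\eta$ consists of the tuples with $d\pi(v_1)=\dots=d\pi(v_m)$. The restriction of $\Theta$ to it is the orthogonal sum of the positive vertical parts and of $mG_m$, where
$$G_m=\frac1m\sum_{i=1}^mG(y_i).$$
Take determinants relative to $\omega$. Then $\Theta^{n-\rho}\wedge\eta^\rho$ is a positive constant times $\det G_m\,d\mathbf p^{\otimes m}$. Hence $J$ has the sign of
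$$\mathbb E\big[\det G_m\cdot\mathbf 1_{\{G_m\text{ has at most one negative eigenvalue}\}}\big].\tag{4}$$
By the law of large numbers, the variable in brackets tends to $\det\mathbb E\,G>0$ in probability. It remains to check uniform integrability.

Put $G'=G+2c\omega$ and $G'_m=G_m+2c\omega$. Then $|\det G_m|\le\det G'_m$, and $\det G'_m\to\det\mathbb E\,G'$ in probability. Expand the exterior power $(G'_m)^b$ into $m^b$ terms. By independence, each term with distinct indices has mean $m^{-b}(\mathbb E\,G')^b$. There are $O(m^{b-1})$ other terms, and by (3) each has mean $O(m^{-b})$. Thus $\mathbb E\det G'_m\to\det\mathbb E\,G'$.

By Scheffé's lemma, the nonnegative variables $\det G'_m$ are uniformly integrable. So (4) tends to $\det\mathbb E\,G$, and $J>0$ for large $m$. □

## 4 From volumes to heights

**4.1. Proposition.** *If $D$ is admissible, then $\lim h_D(y_P)/\hat h(P)\ge0$.*

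The proof occupies this section. It uses the lemmata of Section 7.

**4.2.** Fix $\psi,L',m,M,\vartheta$ as in 3.1. Choose a very ample $H$ on $\mathcal Y$ such that
$$H'=H-D-2M(m-1)\phi^*L'$$
is very ample. Give $H$ and $H'$ the adelic Fubini–Study metrics, and give the rigidified bundle $L'$ its canonical metric. This metrizes $D$ and $\mathcal L_a$. By the parallelogram law, $\mathcal L_a=\mathcal H-\mathcal N$ isometrically, where
$$\mathcal H=\sum_id_iH_i,\qquad\mathcal N=\sum_id_iH_i'+M\sum_{i<j}(a_i\phi_i+a_j\phi_j)^*L'.$$
Both are nef adelic line bundles.

After shrinking $T^0$, choose sections $w_0,\dots,w_e$ of $H$ without common zero over $T^0$. They define finite maps $w:Y_t\to\mathbf P^e$.

Bilinearity gives an isometry
$$(a_i\phi_i-a_j\phi_j)^*L'=(a_i+a_j)(a_i\phi_i^*L'+a_j\phi_j^*L')-a_ia_j(\phi_i+\phi_j)^*L'.$$
Hence $\mathcal L_a$ is an integral combination, with coefficients $O(\sum d_i)$, of finitely many fixed adelic line bundles on $\mathcal Y^m$. Apply Lemma 7.3 to these, obtaining an open set $U\subset\mathcal Y$.

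Let $y=(y_1,\dots,y_m)\in U^m$, and put
$$t_i=q(y_i),\qquad F=\prod_iY_{t_i},\qquad\Delta=\sum_id_i\,(h(t_i)+1).$$
The constants $C_1,C_2,\dots$ below are independent of $a$ and $y$. Sums $\sum_v$ run over the places of a number field containing all the data, with the weights of the absolute height. For a section, $\|\cdot\|_v$ denotes the supremum norm.

**4.3. Lemma.** *For some $k\ge1$ there is a nonzero $s\in H^0(F,k\mathcal L_a)$ with $\sum_v\log\|s\|_v\le C_1k\Delta$.*

**Proof.** Put $H^+=H+H'+2M(m-1)\phi^*L'$. The adelic bundle $\sum d_iH_i^+-\mathcal H-\mathcal N$ is nef. So the arithmetic intersection numbers on $F$ satisfy
$$\mathcal H^n\cdot\mathcal N\le\Big(\sum_id_iH_i^+\Big)^{n+1}=\text{const}\cdot\prod_id_i^{\,e}\cdot\sum_id_i\,\big((H^+)^{e+1}\cdot Y_{t_i}\big).$$
The height of $Y_t$ is $O(h(t)+1)$, because its Chow point is a morphism on $T^0$. Now use 3.1 and Lemma 7.1. □

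Expand $s$ at $y$ in the coordinates $u_j=w_j/w_0$ of the factors $Y_{t_i}$. Let $\iota$ be its index. This is the least value of $\sum_i|\sigma_i|/(kd_i)$ over the multi-indices $\sigma=(\sigma_1,\dots,\sigma_m)$ with nonzero Taylor coefficient.

**4.4. Lemma.** *We have*
$$h_{\mathcal L_a}(y)\ge-C_2\Delta-C_2\,\iota\max_id_i(h(y_i)+1).$$

**Proof.** Choose $\sigma$ attaining the index. All componentwise smaller derivatives of $s$ vanish at $y$. So $\xi=\partial^\sigma s(y)/\sigma!$ is a nonzero element of the fibre of $k\mathcal L_a$ at $y$, independent of the frame.

By 7.3, on the product of the polydiscs around the $y_i$, the bundle $k\mathcal L_a$ has a frame $\ell$ with $|\log\|\ell\|_v|\le c_vk\sum d_i$. Here $(c_v)$ is a fixed adelic constant. Cauchy's inequality yields
$$\log\|\xi\|_v\le\log\|s\|_v+2c_vk\sum_id_i-\sum_i|\sigma_i|\log r_v(y_i).$$
Sum over $v$ and use $k\,h_{\mathcal L_a}(y)=-\sum_v\log\|\xi\|_v$. □

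Let $\nu$ be the degree of the finite flat map $w:F\to(\mathbf P^e)^m$. It does not depend on the $t_i$.

**4.5. Lemma.** *There is a nonzero multihomogeneous polynomial $\Phi$ of degrees $\nu kd_1,\dots,\nu kd_m$ and height at most $C_3k\Delta$ whose index at $w(y)$, relative to these degrees, is at least $\iota/\nu$.*

**Proof.** A suitable product of powers of pulled-back coordinate sections of $H'$ and $L'$ is a nonzero section $s'$ of $k\mathcal N$ on $F$. It satisfies $\sum_v\log\|s'\|_v=O(k)$. Let $\Phi$ be the norm under $w$ of the section $ss'$ of
$$k\mathcal H=w^*\mathcal O(kd_1,\dots,kd_m).$$
By the Cayley–Hamilton theorem, $s$ divides $w^*\Phi$ near $y$. This proves the assertion on the index.

The Nullstellensatz over the coordinate ring of $T^0$ gives $\max_j\|w_j(z)\|_v\ge e^{-\kappa_v(t)}$ for all $z\in Y_t(\mathbb C_v)$, where $\sum_v\kappa_v(t)=O(h(t)+1)$. Hence, on the torus where all coordinates have absolute value one,
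$$\log|\Phi|_v\le\nu\Big(\log\|ss'\|_v+k\sum_id_i\kappa_v(t_i)\Big).$$
The coefficients of $\Phi$ are bounded by its supremum on this torus. Summing over $v$ gives the height bound. □

**4.6. Proof of 4.1.** Suppose that the limit is less than $-\gamma$, with $\gamma>0$. Choose $C_4$ with $h(y_P)+1\le C_4\hat h(P)$ for almost all $P$, and put $\iota_0=\gamma/(4C_2C_4)$. Let $C_5$ be the constant of 7.2 for the index $\iota_0/\nu$. Let $\kappa$ be given by 2.3.b) for $w$ and $C_5$.

For any $\tau>0$, almost all $P$ satisfy the conclusion of 2.3.b) together with
$$y_P\in U,\quad h_D(y_P)\le-\gamma\hat h(P),\quad h(y_P)+1\le C_4\hat h(P),\quad h(q(y_P))+1\le\tau\hat h(P).$$
Let $P_1,\dots,P_m$ be the first members of a $c$-chain of such points, with $c\ge\max(m,4)$. Put $y_i=y_{P_i}$. For a large real number $R$, choose integers $a_i$ with
$$(1-1/c)R\le a_i\|P_i\|\le R.$$
Then
$$\tfrac12R^2\le d_i\hat h(P_i)\le R^2,\quad \frac{d_i}{d_{i+1}}\ge\frac c2,\quad\Delta\le m\tau R^2,\quad\|a_iP_i-a_jP_j\|\le\frac{3R}{c}.$$
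As $\psi$ is Lipschitz for the Néron–Tate norms and $m\ge2$,
$$h_{\mathcal L_a}(y)\le-\gamma R^2+C_6R^2/c^2.$$
If $\iota\le\iota_0$, Lemma 4.4 gives
$$h_{\mathcal L_a}(y)\ge-C_2m\tau R^2-\gamma R^2/4.$$
For small $\tau$ and large $c$ these inequalities are incompatible. Thus $\iota>\iota_0$.

For $c\ge2C_5$ we may apply 7.2 to the polynomial $\Phi$ of 4.5. Some $w(y_i)$ is then a zero of a nonzero form of degree at most $C_5$ and height at most
$$C_7\Delta/d_i\le2C_7m\tau\,\hat h(P_i).$$
Neither $C_7$ nor $\kappa$ depends on $\tau$ or $c$. For small $\tau$, this contradicts the choice of $\kappa$. □

## 5 The average class versus the minimal slope

**5.1. Lemma.** *The variety $S=\pi(Y)$ is a coset of $B\ne0$. The number $\alpha(N)$ depends only on $N|_B$, and it is nonnegative if $N|_B$ is nef.*

**Proof.** Let $\psi:A\to A/B$ be the quotient map. By 3.3 and 4.1, for every $k$,
$$k\lim\frac{\hat h_{L'}(\psi P)}{\hat h(P)}\le\lim\frac{h_H(y_P)}{\hat h(P)}<\infty.$$
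So $\psi(P)$ is slow, and in particular $B\ne0$. By 2.3.a), $\psi\pi$ is constant on $Y$. Hence $S$ is a coset of $B$.

Write $P=P'+P''$ with $P'\in B$ and $P''$ in a fixed complementary abelian subvariety. Then $P''$ is slow, and $\alpha(N)=\lim\hat h_N(P')/\hat h(P)$. □

The restriction $\mathrm{NS}(A)_{\mathbb Q}\to\mathrm{NS}(B)_{\mathbb Q}$ is surjective. So $\alpha$ lies in the cone $\mathcal C$ of linear forms on $\mathrm{NS}(B)_{\mathbb R}$ which are nonnegative on nef classes. We regard the elements of $\mathcal C$ also as movable classes on $A$.

**5.2. Lemma.** *For every $\beta\in\mathcal C$ one has $\beta(N_B)\ge\mu_1(E,\beta)$.*

**Proof.** First let $\beta=H^{b-1}$, with $H$ an ample line bundle on $B$. Since $\pi$ is surjective and $t$ is generic, $S$ is a geometric generic fibre of $A\to A/B$. Harder–Narasimhan filtrations commute with extension of the ground field [HL, §§1.3, 1.6]. So the last quotient in the $H$-filtration of $E|_S$ is defined over the function field of $A/B$, and it extends to a torsion-free quotient of $E$. Therefore the minimal $H$-slope of $E|_S$ is at least $\mu_1(E,\beta)$.

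Let $C\subset S$ be a general complete intersection of $b-1$ members of $|kH|$, with $k$ large. For $b=1$ take $C=S$. By the restriction theorem [HL, Chapter 7], applied to the graded pieces, the minimal slope $\mu$ of the vector bundle $E|_C$ satisfies
$$\mu\ge k^{b-1}\mu_1(E,\beta).$$
The class $\mathcal O(1)-\mu\cdot(\text{fibre})$ is nef on $\mathbf P(E|_C)$ [La, Theorem 6.4.15]. Pull it back to $\pi^{-1}(C)\subset Y$, which has pure dimension $f+1$, and take the top power. This gives
$$D_0^{f+1}\cdot\pi^{-1}(C)\ge(f+1)\delta\mu,$$
that is, $k^{b-1}\beta(N_B)\ge\mu$. The assertion follows for this $\beta$.

The rays of such classes are dense in the interior of $\mathcal C$. Indeed, for $\beta$ in the interior, maximize $H^b$ on the compact set of real nef classes with $\beta(H)=1$. A nef class on $B$ which is not ample has $H^b=0$. So the maximum is attained at an ample class, and there $H^{b-1}$ is proportional to $\beta$.

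The function $\mu_1(E,\cdot)$ is finite, and it is the infimum of the slopes of the torsion-free quotients of $E$. It is therefore concave and homogeneous, and continuous in the interior of $\mathcal C$. This proves the inequality in the interior. For arbitrary $\beta\in\mathcal C$, an interior class $\beta'$ and $\tau>0$,
$$(\beta+\tau\beta')(N_B)\ge\mu_1(E,\beta+\tau\beta')\ge\mu_1(E,\beta)+\tau\mu_1(E,\beta').$$
Let $\tau\to0$. □

**5.3. Proof of 2.1.** By 5.1, Proposition 3.4 applies. Together with 4.1, it gives $\lim h(x_P)/\hat h(P)\ge\alpha(N)$ whenever $N_B-N|_B$ is ample. Letting $N|_B$ tend to $N_B$ and using 5.2, we obtain
$$\lim h(x_P)/\hat h(P)\ge\alpha(N_B)\ge\mu_1(E,\alpha).$$
This contradicts (2). □

## 6 End of the proof

From here on, $O(1)$ denotes a bounded function. We use $h_N(P)=\hat h_N(P)+O(\|P\|+1)$.

**6.1. Lemma.** a) *Let $\pi:X\to A$ be a projective morphism, $D$ a line bundle on $X$, and $\pi^*E'\to D$ a homomorphism, with $E'$ torsion-free. Suppose that it is nonzero on the fibre at $x$ and that $E'$ is locally free at $\pi x$. Then $h_D(x)\ge\lambda_1(E',\pi x)-O(1)$.*

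b) *One has $\sum_i\lambda_i(E,P)\le h_{\det E}(P)+O(1)$.*

**Proof.** a) Choose generating sections of $E'\otimes L^{\otimes k}$. Their images are sections of $D+k\pi^*L$ which do not all vanish at $x$. The height of the vector of their values is at most $h_D(x)+k\hat h(\pi x)+O(1)$. It also equals $h(x')+k\hat h(\pi x)+O(1)$, where $x'\in\mathbf P(E')$ is the induced point.

b) Generating sections of $E\otimes L^{\otimes k}$ embed $\mathbf P(E_P)$ as a linear subspace of a fixed projective space, whose height restricts to $h+k\hat h(P)+O(1)$. The Plücker coordinates of this subspace are values of sections of $\det E+rkL$. So its height is at most $h_{\det E}(P)+rk\hat h(P)+O(1)$. By the absolute Siegel lemma [RT], it has a basis whose heights add up to at most its own height plus a constant. □

**6.2. Proof of Theorem 1.3.** Fix $\alpha\in\mathcal K$ and $i$. Let $E'\subset E$ be the step of the Harder–Narasimhan filtration with $\mu_1(E',\alpha)=\mu_i(E,\alpha)$. Its rank is at least $r-i+1$. Where $E'$ is a subbundle, among any $i$ independent points of $\mathbf P(E_P)$ there is one which does not vanish on $E'_P$. So 6.1.a) gives
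$$\lambda_i(E,P)\ge\lambda_1(E',P)-O(1).$$

Proposition 2.1 now bounds every $\lambda_i(E,P)/\hat h(P)$ from below, with arbitrarily small error, by $\mu_i(E,\alpha)$. Lemma 6.1.b) bounds their sum from above, with arbitrarily small error, by $\alpha(\det E)=\sum_i\mu_i(E,\alpha)$. Consequently, for every $\varepsilon>0$ there is a neighbourhood $\mathcal V$ of $\alpha$ such that
$$\big|\lambda_i(E,P)/\hat h(P)-\mu_i(E,\alpha)\big|\le\varepsilon\qquad(i=1,\dots,r)\tag{5}$$
for all $P$ with $\bar\alpha_P\in\mathcal V$, outside a negligible set.

We must still replace $\alpha$ by $\bar\alpha_P$. Let $Q$ be any point with $\bar\alpha_Q\in\mathcal V$. The set of all $kQ+\zeta$, with $k\ge1$ and $\zeta$ torsion, is not negligible, because torsion points are Zariski dense. All its points have the normalized class $\bar\alpha_Q$. One of them therefore satisfies both (5) and its analogue for the class $\bar\alpha_Q$. Hence
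$$|\mu_i(E,\bar\alpha_Q)-\mu_i(E,\alpha)|\le2\varepsilon.$$
So (1) holds with $3\varepsilon$ for $\bar\alpha_P\in\mathcal V$, outside a negligible set. Finitely many such neighbourhoods cover $\mathcal K$. □

**6.3. Proof of Corollary 1.4.** Choose $Z$ and $c$ so that the points outside $Z$ violating (1) contain no $c$-chain. Cover the unit sphere of $\Gamma\otimes\mathbb R$ by at most $(1+4c)^\rho$ sets of diameter at most $1/c$.

Consider the violating points of height at least $c$ whose directions lie in one of these sets. Let $u$ be the infimum of their heights. Select one of height at most $2u$, discard all those of height at most $2cu$, and repeat. The selected points would form a chain, so the process stops after fewer than $c$ steps. Finally replace $c$ by $1+4c$. □

**6.4. Proof of Theorem 1.5.** For $\alpha\in\mathcal K$, let $E'\subset E$ be the maximal destabilizing subsheaf. Then $\mu_1(E',\alpha)\ge\alpha(\det E)/r$. The map $\pi^*E'\to D$ is nonzero outside a proper closed subset of $X$. By 6.1.a) and 2.1, the assertion holds for the points $x$ with $\bar\alpha_{\pi x}$ in a neighbourhood of $\alpha$. Again finitely many neighbourhoods cover $\mathcal K$. □

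**6.5. Proof of Corollary 1.6.** a) Outside codimension two in $A$, the map $\pi$ is finite and flat. So
$$\det\pi_*(kD)=k\operatorname{Nm}D+\det\pi_*\mathcal O_X\qquad(k\in\mathbb Z).$$
Apply 1.5 to $kD$ and $-kD$ with $k$ large, and divide by $k$.

b) Let $F$ be the fibre and put $E=\pi_*(-K_X)$. Since $K_A=0$, outside codimension two $E$ is associated with the nonzero representation $H^0(F,-K_F)$ of $\operatorname{Aut}F$. The identity component of this algebraic group is semisimple [Dz]. So $\det E$ is torsion, and 1.5 applies.

The map $C^{(d)}\to\operatorname{Pic}^dC$ is a projective bundle outside the locus of special line bundles. For $d\ge g$, that locus is empty or has dimension at most $2g-2-d\le g-2$. □

**6.6. Proof of Theorem 1.7.** a) The scheme $\mathbf P(E)$ parametrizes the divisors in the systems $|\Lambda|$. The universal divisor has class $\mathcal Q+\mathcal O(1)$. The function $h_{\mathcal T}$ is a Weil height for the Deligne pairing of $n$ copies of $\mathcal T$ on this divisor (see [Zh, §1]). That pairing is $N+\deg V\cdot\mathcal O(1)$. Thus
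$$h_{\mathcal T}(D)=h_N(\Lambda)+\deg V\cdot h(D)+O(1)\qquad(D\in|\Lambda|),$$
and the claim follows from 1.3.

b) Normalize $\mathcal Q$ along $x$. Then $N=0$, $r=d-g+1$, and $\det E$ is numerically equivalent to $\Theta$. The bundle $E$ is $\Theta$-stable by Kempf [Ke] for $d=2g-1$, and by Ein and Lazarsfeld [EL] for $d\ge2g$. Every $\alpha_\Lambda$ is a multiple of $\Theta^{g-1}$, so the correction term in a) vanishes.

The Jacobian is simple. By the Mordell–Lang theorem, a proper closed subset meets a group of finite rank in a finite set. A sparse set meets it in a set of bounded height, as in 6.3. □

## 7 Some technical lemmata

**7.1. Lemma.** (Small sections.) *Let $F$ be a projective variety of dimension $n$ over a number field. Let $\mathcal H$ and $\mathcal N$ be ample line bundles whose adelic metrics are uniform limits of nef model metrics. Suppose that $\mathcal L=\mathcal H-\mathcal N$ is big, and let*
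$$\beta>\mathcal H^n\cdot\mathcal N/\operatorname{vol}(\mathcal L),$$
*with the absolute normalization of the intersection number. Then, for some $k\ge1$, there is a nonzero $s\in H^0(F,k\mathcal L)$ with $\sum_v\log\|s\|_v\le k\beta$.*

**Proof.** By approximation, we may assume that both metrics come from ample hermitian $\mathbb Q$-line bundles on one model. Normalize $\chi_{\sup}$ by the degree of the field. Yuan's theorem [Yu, Theorem 2.2] states that, for divisible $k$,
$$\chi_{\sup}(k\mathcal L)\ge\frac{\mathcal H^{n+1}-(n+1)\mathcal H^n\cdot\mathcal N}{(n+1)!}\,k^{n+1}+o(k^{n+1}).$$
We have $\mathcal H^{n+1}\ge0$ and $h^0(k\mathcal L)\sim\operatorname{vol}(\mathcal L)k^n/n!$. Minkowski's first theorem gives the section. □

**7.2.** We quote Faltings' product theorem [Fa, §3], in the form of the Corollary in [Ev, §1].

**Lemma.** *Given $m\ge2$, $e\ge1$ and $\iota>0$, there is a constant $C$ with the following property. Let $\Phi$ be a nonzero multihomogeneous polynomial on $(\mathbf P^e)^m$ over $\overline{\mathbb Q}$, of degrees $\delta_1,\dots,\delta_m$ with $\delta_i/\delta_{i+1}\ge C$. Suppose that its index at $(z_1,\dots,z_m)$, relative to these degrees, exceeds $\iota$. Then some $z_i$ is a zero of a nonzero form of degree at most $C$ and height at most*
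$$C\,\big(h(\Phi)+\delta_1+\dots+\delta_m\big)/\delta_i.$$

The references give a proper subvariety through $z_i$ with such bounds for its degree and height. Its Chow form supplies the required form.

**7.3.** An *adelic constant* is a family $(c_v)$ of nonnegative numbers, indexed by the places of a fixed number field, with only finitely many nonzero.

**Lemma.** (Polydiscs.) *Let $w$ be as in 4.2, and let finitely many adelic line bundles on $\mathcal Y^m$ be given. There are a dense open $U\subset q^{-1}(T^0)$, a constant $C$ and an adelic constant $(c_v)$ with the following properties. The functions $u_j=w_j/w_0$ are étale coordinates along the fibres of $q$ on $U$. Every $y\in U$ has radii $0<r_v(y)\le1$ with*
$$-\sum_v\log r_v(y)\le C(h(y)+1)$$
*such that:*

a) *the open polydisc of radius $r_v(y)$ around $u(y)$ lifts analytically to a neighbourhood $\mathbb D_v(y)$ of $y$ in $Y_{q(y)}(\mathbb C_v)$;*

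b) *on every product $\mathbb D_v(y_1)\times\dots\times\mathbb D_v(y_m)$, each of the given bundles has a frame $\ell$ with $|\log\|\ell\|_v|\le c_v$.*

**Proof.** Each of the given bundles is a difference of very ample ones. Its metric differs from the corresponding quotient of standard metrics by at most an adelic constant. The associated embeddings of $\mathcal Y^m$ are Lipschitz for the chordal distances, with constant one at all but finitely many places.

So there are $\epsilon_v\in(0,1]$, all but finitely many equal to one, with the following property. On a product of open balls of radius $\epsilon_v$, a projective coordinate which is largest at the centre remains largest, up to a factor two if $v$ is archimedean. Quotients of such coordinates are frames as in b). It remains to find polydiscs inside these balls.

The map $(q,u)$ is generically étale. Choose $U$ with coordinate ring
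$$\mathcal O(T^0)[u,z,\Xi^{-1}]/(\Psi),$$
where $\partial\Psi/\partial z$ is invertible. Fix generators of this ring which include $\Xi^{-1}$, $(\partial\Psi/\partial z)^{-1}$ and the affine coordinates of $\mathcal Y$ in the chart $w_0\ne0$. Let $R_v(y)$ be the maximum of $1$ and their absolute values at $y$. Then $\sum_v\log R_v(y)=O(h(y)+1)$.

Keep $q(y)$ fixed. Rouché's theorem at archimedean places, and Hensel's lemma at the others, solve $\Psi=0$ for $z$ on the open polydisc of radius
$$r_v(y)=e^{-c'_v}R_v(y)^{-C'}.$$
Here the adelic constant $(c'_v)$ and the exponent $C'$ are independent of $y$. After increasing them, the solution stays in $U$ and within distance less than $\epsilon_v$ of $y$. □
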